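\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries \arabic*}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\FF{\mathbb{F}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\NN{\mathbb{N}}
\def\co{\mathcal{O}}\def\cb{\mathcal{B}}\def\cH{\mathcal{H}}
\def\cl{\mathcal{L}}\def\cp{\mathcal{P}}\def\ck{\mathcal{K}}
\def\Lam{\Lambda}\def\ome{\omega}
\def\pf{\noindent{\bf Proof.} }
\def\qed{ Q.E.D.}

\title{Non-Archimedean valuations as finitely additive measures:\\ intrinsic volumes and kinematic formulas for $p$-adic definable sets.}
\author{Claude}
\date{Autonomous unpublished manuscript}

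\begin{document}
\maketitle

\begin{abstract}
Alesker's non-Archimedean algebra of valuations was defined without a class of sets on which its elements could be evaluated. We realize it by finitely additive measures on all bounded semialgebraic or subanalytic subsets of a $p$-adic vector space, with the product given by intersections. For this we construct an Euler characteristic and intrinsic volumes of such sets, with arbitrary singularities. They depend only on the underlying metric space, satisfy the principal kinematic formula in all degrees, and are characterized on polyhedra by a Hadwiger type theorem.
\end{abstract}

\tableofcontents

\section{Introduction.}
\begin{paragraphlist}
\item The intrinsic volumes $V_0=\chi,V_1,\dots,V_n$ are the basic valuations on convex bodies in $\mathbb R^n$. They owe this role to Hadwiger's characterization and the principal kinematic formula (see \cite{KR}), and to Weyl's theorem that they are determined by the metric. Fu \cite{Fu} and Br\"ocker and Kuppe \cite{BK} extended them, together with the kinematic formula, to subanalytic and o-minimal sets.

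\item Building on \cite{AB}, Alesker \cite{A1} attached to a vector space $V$ over a non-Archimedean local field a graded algebra $Val^\infty(V)$, modeled on smooth even translation invariant valuations. Two matters were left open there. One was the Hodge-Riemann relations, which were formulated in \cite{A2} and proved in \cite{A3}. The other is more basic. Elements of $Val^\infty(V)$ are sections of line bundles over Grassmannians, and they had no interpretation as measures on sets. The present paper deals with this second problem.

\item The main difficulty is the lack of an Euler characteristic. Serre's invariant of compact $p$-adic manifolds \cite{Se} takes values in a finite group. By Cluckers and Haskell \cite{CH}, an additive invariant of $p$-adic semialgebraic sets which is preserved by all definable bijections is zero.

Accordingly, the known formulas of $p$-adic integral geometry concern only top-dimensional volumes. Kulkarni and Lerario \cite{KL} and B\"urgisser, Kulkarni, and Lerario \cite{BKL} computed the mean volume of an intersection of submanifolds. Cluckers, Comte, and Loeser \cite{CCL} constructed local densities of definable sets and proved a local Cauchy-Crofton formula. Forey \cite{Fo} obtained a motivic version as a step towards higher curvature invariants. Comte and Halupczok \cite{CoH}, working over $k((t))$, discuss the absence of a suitable Euler characteristic and of Lipschitz-Killing curvatures, and develop Vitushkin variations instead.

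\item Our construction has three steps. First, we write the indicator function of a set as a sum of density functions of weighted strata. The model is McMullen's angle-sum relation for polytopes \cite{McM} and Dutertre's local Gauss-Bonnet formula (see \cite{Du}).

Second, $p$-adic densities oscillate periodically with the radius. The mean value used in \cite{CCL} is not multiplicative: $(-1)^{v(x)}$ has mean density zero at the origin, while $(-1)^{v(x)+v(y)}$ does not. We average instead the grading operators of the above decompositions. These are derivations, and a mean of derivations is a derivation.

Third, the resulting invariants have to be combined over finitely many neighboring lattices, with weights given by Hall's M\"obius function \cite{Ha}. The weights are chosen to invert an average over random linear maps. The use of such maps in place of rotations is in the spirit of Taylor's Gaussian kinematic formula \cite{Ta}.
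\end{paragraphlist}

\section{Main results.}
\begin{paragraphlist}
\item Let $\FF$ be a finite extension of $\QQ_p$, with ring of integers $\co$, uniformizer $\pi$, valuation $v$, and residue field of cardinality $q$. The word \emph{definable} means either semialgebraic throughout, or globally subanalytic throughout.

Let $V$ be an $n$-dimensional $\FF$-vector space with a lattice $\Lam$. We give $V$ the norm $|x|=\min\{|\lambda|: x\in\lambda\Lam\}$ and the Hausdorff measures $\cH^k$, normalized by $\cH^k(\co^k)=1$. The group of motions $G=GL(\Lam)\ltimes V$ carries the Haar measure for which $GL(\Lam)\ltimes\Lam$ has mass 1. Put
$$e_k=\frac{1-q^{-1}}{1-q^{-k-1}}.$$

\begin{theorem}\label{T:main}
One can attach to each bounded definable set $X\subset V$, for every pair $(V,\Lam)$, rational numbers $V_0(X),V_1(X),\dots$ with the following properties.
\newline
(1) $V_k(X\cup Y)+V_k(X\cap Y)=V_k(X)+V_k(Y)$.
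\newline
(2) If $\dim X\leq k$ then $V_k(X)=\cH^k(X)$. If $X$ is a compact analytic submanifold of pure dimension $l\neq k$ then $V_k(X)=0$.
\newline
(3) $V_k(\lambda X)=|\lambda|^kV_k(X)$ for $\lambda\in\FF^\times$.
\newline
(4) (Weyl principle.) If $X$ and $X'$ are isometric then $V_k(X)=V_k(X')$. The ambient spaces may differ, and the isometry need not be definable.
\newline
(5) (Kinematic formula.) For all bounded definable $X,Y\subset V$ and $0\leq j\leq n$,
$$\int_G V_j(X\cap gY)\,dg=\sum_{k+l=n+j}\frac{e_ke_l}{e_je_n}\,V_k(X)V_l(Y).$$
\end{theorem}

We call $\chi:=V_0$ the Euler characteristic. The case $j=\dim X+\dim Y-n$ of (5) is the affine form of the formula of \cite{KL}, \cite{BKL}.

Since $\Lam$ is a disjoint union of $q^n$ translates of $\pi\Lam$, additivity and homogeneity force $V_k(\Lam)=0$ for $k<n$. Thus the lower intrinsic volumes measure singularities.

\begin{example}\label{Ex}
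1) For odd $p$ the set $\{x^2:x\in\co\}\subset\FF$ has $\chi=3/4$.
\newline
2) Let $C\subset V$ be the cone, with its vertex, over a compact definable submanifold of $\mathbb P(V)$ of dimension $k-1$. Then $\chi(C\cap\Lam)=1-\cH^k(C\cap \Lam)$. For a plane cubic whose reduction is smooth and has $q+1-a$ points, this equals $a/(q+1)$.
\end{example}

\item A \emph{polyhedron} is a Boolean combination of sets $\{|\ell|\leq|\ell'|\}$, where $\ell,\ell'$ are affine functions on $V$. The next analogue of Hadwiger's theorem needs no continuity assumption.

\begin{theorem}\label{T:hadwiger}
Every $G$-invariant finitely additive complex valued function on bounded polyhedra is a unique linear combination of $V_0,\dots,V_n$.
\end{theorem}

\item A \emph{compact convex set} is a translate of a compact $\co$-submodule of $V$. Such sets generate a ring of sets, called the convex ring. A finitely additive function $\phi$ on it is \emph{continuous} if $g\mapsto\phi(gA)$ is continuous on $GL(V)$ for each compact convex $A$. It is \emph{smooth} if its stabilizer in $GL(V)$ is open.

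The spaces $Val(V)$ and $Val^\infty(V)$ of \cite{A1} are recalled in Section \ref{S:val}. So is the Crofton measure $m_\phi$ of $\phi\in Val_k^\infty(V)$, which lives on affine subspaces of codimension $k$.

\begin{theorem}\label{T:val}
(1) Over any non-Archimedean local field, $Val(V)$ (resp.\ $Val^\infty(V)$) is canonically the space of continuous (resp.\ smooth) translation invariant finitely additive functions on the convex ring.
\newline
(2) Over $\FF$, the formula
\begin{equation}\label{E:ext}
\phi(X)=\int\chi(X\cap E)\,dm_\phi(E)
\end{equation}
extends each $\phi\in Val_k^\infty(V)$ to a translation invariant, $k$-homogeneous, finitely additive function on all bounded definable sets. The extension is linear and $GL(\Lam)$-equivariant in $\phi$, and takes the normalized spherical vector to $V_k$. Pull-back to a subspace becomes restriction.
\newline
(3) For homogeneous $\phi,\psi\in Val^\infty(V)$ and bounded definable $X,Y$,
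\begin{align*}
(\phi\cdot\psi)(X)&=\int\phi(X\cap E)\,dm_\psi(E),\\
\int_G\phi(X\cap gY)\,dg&=\sum_{l=0}^n\frac{e_le_{n-l}}{e_n}\,(\phi\cdot V_{n-l})(X)\,V_l(Y).
\end{align*}
\end{theorem}

\item Unlike in the real case, $\chi$ depends on $\Lam$. This cannot be avoided, already on polyhedra (Proposition \ref{P:nogo}). We do not claim uniqueness of the $V_k$ beyond polyhedra. Definable sets in positive characteristic and the motivic setting are not treated here.
\end{paragraphlist}

\section{Reminder on definable sets and lattices.}
\begin{paragraphlist}
\item We use the following standard facts, see \cite{SD}, \cite{DD}, \cite{CCL}. A \emph{stratum} is a definable analytic submanifold of pure dimension, and a \emph{stratification} is a finite partition into strata. Finitely many definable sets and maps admit a compatible stratification such that the maps are analytic of constant rank on each stratum. In particular Sard's theorem holds. One has $\dim(\overline X\setminus X)<\dim X$. Definable choice holds, and the finite members of a definable family have bounded cardinality.

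Whitney's conditions are generic by \cite{CCL}. We need two consequences.
\begin{itemize}
\item[(Wa)] Let $S,S'$ be strata. For $x\in S$ outside a definable set of smaller dimension, every limit of $T_yS'$, as $y\in S'$ tends to $x$, contains $T_xS$.
\item[(Wb)] For a stratum $S'$ and any point $x$, one has $dist(y-x,T_yS')=o(|y-x|)$ as $y\in S'$ tends to $x$.
\end{itemize}

\item For a lattice $L$ let $\cH^k_L$ be the Hausdorff measure of the corresponding norm. On a $k$-dimensional stratum $S$ it is the density which gives $T_xS\cap L$ mass 1. For $x\in S$ and large $j$ one has $\cH^k_L(S\cap(x+\pi^jL))=q^{-jk}$. ``Almost everywhere on $S$'' refers to this measure.

\emph{Constructible} functions on a definable set form the $\QQ$-algebra generated by $|g|$ and $v(g)$, for definable $g$ with values in $\FF^\times$. They include the indicator functions of definable subsets. Each of them is locally constant on the strata of some stratification. Integer variables are allowed, as valuations of field variables. We use two theorems.
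\begin{itemize}
\item (\cite{De}, \cite{Cl}.) An absolutely convergent parametric integral of a constructible function over $\FF^k$ is constructible.
\item (\cite{CCL}, \S 2.2.) For a bounded constructible function $\theta$ on $P\times\NN$ there is $e\geq1$ such that, as $j\to\infty$ in any residue class modulo $e$, the function $\theta(\cdot,j)$ converges pointwise to a constructible function on $P$.
\end{itemize}

\begin{lemma}\label{L:support}
Let $f$ be a constructible function and $\rho$ a definable map on the same set.
\newline
(1) If $f$ vanishes on each fiber of $\rho$ outside a definable set of dimension $\leq k$, then $f$ vanishes outside a definable set all of whose fibers have dimension $\leq k$.
\newline
(2) If $\rho(\{f\neq0\})$ is covered by countably many definable sets of dimension $\leq k$, then it is contained in one such set.
\end{lemma}
\pf Stratify so that on each stratum $f$ is locally constant and $\rho$ has constant rank. If $f$ is not zero on a stratum, it is nowhere zero on an open part of it. This bounds the dimension of the fibers, respectively of the image, of the whole stratum by $k$.\qed

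\begin{lemma}\label{L:families}
Let $f$ be a bounded constructible function on $P\times\FF^m$ such that each $f(s,\cdot)$ vanishes outside a definable set of dimension $\leq k$. Then
$$q^{jk}\int_{x+\pi^j\co^m}f(s,y)\,d\cH^k(y)$$
is a bounded constructible function of $(s,x,j)$.
\end{lemma}
\pf By Lemma \ref{L:support}(1) we may assume that $f$ is carried by one stratum whose non-empty fibers over $P$ are $k$-dimensional manifolds. For each tangent space $T$ of a fiber, some coordinate projection maps $T\cap\co^m$ onto $\co^k$. Partition the stratum according to this projection. It has Jacobian of norm 1 and finite fibers of bounded cardinality. By definable choice we can partition further to make it injective for each $s$. The integral becomes a finite sum of integrals of bounded constructible functions over balls of radius $q^{-j}$ in $\FF^k$.\qed

\item Let $\mu$ be the M\"obius function of the poset of lattices in $V$. By \cite{Ha} (see also \cite{A3}, Lemma 4.1), $\mu(L,\Lam)=(-1)^iq^{\binom i2}$ if $\pi\Lam\subset L\subset\Lam$ and $[\Lam:L]=q^i$, and $\mu(L,\Lam)=0$ for all other $L$. Put $\kappa_n=\prod_{i=1}^n(1-q^{-i})$, so that $e_n=\kappa_1\kappa_n/\kappa_{n+1}$, and define
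\begin{equation}\label{E:omega}
\ome_\Lam(L)=\frac{e_n}{\kappa_n}\,\mu(L,\Lam)\,[\Lam:L]^{-n-1}.
\end{equation}

\begin{lemma}\label{L:omega}
(1) For a subspace $T\subset V$ and a lattice $M\subset T$ one has $\sum_{L\cap T=M}\ome_\Lam(L)=\ome_{\Lam\cap T}(M)$. In particular $\sum_L\ome_\Lam(L)=1$.
\newline
(2) $\sum_L\ome_\Lam(L)[\Lam:L]=e_n$.
\newline
(3) If $A$ is uniformly distributed in $End(\Lam)$ and $L\subset\Lam$ is a lattice, then $A\Lam=L$ with probability $\kappa_n[\Lam:L]^{-n}$.
\end{lemma}
\pf (1) We may assume that $T$ is a hyperplane and that $M$ lies between $\pi(\Lam\cap T)$ and $\Lam\cap T$, with index $q^i$. Among the lattices between $\pi\Lam$ and $\Lam$ with $L\cap T=M$, there are $q^i$ of index $q^i$ and one of index $q^{i+1}$. Their total weight is
$$\frac{\kappa_1}{\kappa_{n+1}}(-1)^iq^{\binom i2-ni}(1-q^{-n-1})=\ome_{\Lam\cap T}(M).$$
(2) By the $q$-binomial theorem, $\sum_L\mu(L,\Lam)[\Lam:L]^{-n}=\prod_{i=0}^{n-1}(1-q^{i-n})=\kappa_n$.
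\newline
(3) These $A$ form a coset $A_0GL(\Lam)$, whose measure is $|\det A_0|^n\kappa_n$.\qed
\end{paragraphlist}

\section{The codimension operator.}\label{S:N}
\begin{paragraphlist}
\item Let $\cb=\cb(V)$ be the space of bounded constructible functions on $V$. Let $L\subset V$ be a compact $\co$-submodule, not necessarily of full rank. Let $E$ be its span and $m=\dim E$. Each coset of $E$ has a metric with unit balls $x+L$, and Hausdorff measures $\cH_L^k$.

Let $\cb^c_E\subset\cb$ consist of the functions which vanish on each coset of $E$ outside a definable set of dimension $\leq m-c$. Thus $\cb=\cb_E^0\supset\dots\supset\cb_E^{m+1}=0$. Write $\cb^c=\cb^c_V$. By Lemma \ref{L:support}(1), $\cb^c_E\subset\cb^c$.

For $f\in\cb^c_E$ and $t\in\ZZ$ put
$$\theta^{L,c}_jf(x)=q^{j(m-c)}\int_{x+\pi^jL}f\,d\cH_L^{m-c},\qquad \Theta_t^{L,c}f=\lim_{i\to\infty}\theta^{L,c}_{t+i!}f .$$
By Lemma \ref{L:families} and the theorem on limits, $\Theta_t^{L,c}f$ exists, belongs to $\cb$, and is periodic in $t$. On each coset it vanishes outside the support of $f$. It also equals $f$ at every point near which $f$ is a constant multiple of the indicator function of an $(m-c)$-dimensional submanifold of the coset. The remaining points of the support lie in a definable set of dimension $<m-c$. Hence $\Theta_t^{L,c}$ is a projection of $\cb^c_E$ with kernel $\cb_E^{c+1}$, and
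\begin{equation}\label{E:split}
\cb=\bigoplus_{c=0}^m\Theta_t^{L,c}(\cb^c_E).
\end{equation}

\item Let $N_t^L$ be the operator which acts on the $c$-th summand of (\ref{E:split}) as multiplication by $c$. Explicitly,
\begin{equation}\label{E:rec}
f_0=f,\qquad f_{c+1}=f_c-\Theta_t^{L,c}f_c,\qquad N_t^Lf=\sum_{c\geq1}f_c.
\end{equation}
By induction on $c$, each $f_c$ is periodic in $t$. Define $N^Lf$ as the mean of $N^L_tf$ over a period, and put
$$\Gamma^L_c=\binom{N^L}{c}=\frac{1}{c!}N^L(N^L-1)\cdots(N^L-c+1).$$
We call $N^L$ the \emph{codimension operator}. The function $\Gamma_c^Lf$ plays the role of the external angle in codimension $c$.

\begin{proposition}\label{P:N}
(1) $N^L$ is linear, acts coset by coset, and is compatible with affine isomorphisms. It is local: if $f=0$ on an open subset of a coset, then $N^Lf=0$ there. Also $N^{\lambda L}=N^L$ for $\lambda\in\FF^\times$.
\newline
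(2) $N^L$ preserves each $\cb^c_E$. One has $\Gamma_c^L(\cb)\subset\cb^c_E$, and $\Gamma^L_cf-f\in\cb_E^{c+1}$ for $f\in\cb^c_E$.
\newline
(3) If $L$ is a lattice and $Z$ is a closed stratum of codimension $c$, then $N^L1_Z=c\,1_Z$.
\newline
(4) Let $L',L''$ be lattices in spaces $V',V''$, and write $(f\boxtimes h)(x,y)=f(x)h(y)$. Then
$$\Gamma_c^{L'\oplus L''}(f\boxtimes h)=\sum_{a+b=c}\Gamma^{L'}_af\boxtimes\Gamma_b^{L''}h.$$
\end{proposition}
\pf Part (1) follows from (\ref{E:rec}) and the equality $N_t^{\pi L}=N^L_{t+1}$. Each $N_t^L$, and hence $N^L$, preserves the filtration and acts as $c$ on $\cb_E^c/\cb_E^{c+1}$. This gives (2). Part (3) holds because $\Theta_t^{L,c}1_Z=1_Z$.

For (4), note that balls of $L'\oplus L''$ are products of balls, and that the Hausdorff measure of a product of strata is the product measure. Therefore
$$\Theta_t^{L'\oplus L'',a+b}(f\boxtimes h)=\Theta_t^{L',a}f\boxtimes\Theta_t^{L'',b}h\quad\text{for } f\in\cb^a,\ h\in\cb^b.$$
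So $\boxtimes$ respects the gradings (\ref{E:split}), and $N_t(f\boxtimes h)=N_tf\boxtimes h+f\boxtimes N_th$ for all $f,h$. This identity survives averaging over $t$. Vandermonde's identity for two commuting operators now gives (4).\qed
\end{paragraphlist}

\section{Dependence on the lattice.}\label{S:change}
\begin{paragraphlist}
\item In this section we show that, along a stratum, the codimension operator sees only the image of $L$ in the normal space. Keep $L,E,m$ as above and fix a lattice $M\subset V$.

Call a linear subspace $T$ \emph{admissible} if $M+T=L+T$. This implies $E+T=V$. A subspace which contains an admissible one is admissible. Admissibility is an open condition on the Grassmannian. Indeed, in a local trivialization of the bundle $V/T$, the images of $M$ and $L$ are locally constant by Nakayama's lemma as long as they are lattices.

Call a stratum admissible if all its tangent spaces are. For $f,h\in\cb$ write $f\sim h$ if $f=h$ almost everywhere on every admissible stratum.

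\begin{theorem}\label{T:change}
If $f\sim h$ then $N^Mf\sim N^Lh$. In particular $\Gamma^M_cf\sim\Gamma_c^Lf$.
\end{theorem}

\item We need two lemmas.

\begin{lemma}\label{L:nbhd}
Let $S$ be an admissible stratum.
\newline
(1) Given a stratification of $V$, almost every $x\in S$ has a neighborhood in $V$ in which all strata are admissible.
\newline
(2) If $f\sim h$, then almost every $x\in S$ has a neighborhood in $V$ on which $f=h$.
\end{lemma}
\pf Part (1) follows from (Wa), compactness of Grassmannians, and openness of admissibility. For (2), choose a stratification such that $f-h$ is locally constant on the strata. In each stratum the points with admissible tangent space form an open definable subset. There $f-h$ vanishes almost everywhere, hence everywhere. Now apply (1).\qed

\begin{lemma}\label{L:density}
If $f\in\cb^c$, $h\in\cb^c_E$, and $f\sim h$, then $\Theta_t^{M,c}f\sim\Theta_t^{L,c}h$.
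\end{lemma}
\pf By Lemma \ref{L:nbhd}(2) and locality, $\Theta_t^{M,c}f\sim\Theta_t^{M,c}h$. So we may assume that $f=h$, and then that $c\leq m$.

\underline{Step 1.} Normalize the Haar measure $da$ on $V/E$ so that $\cH^n_M$ is the product of $\cH^m_L$ and $da$. For an admissible stratum $Y$ of codimension $b$ we claim that
\begin{equation}\label{E:coarea}
\cH_M^{n-b}|_Y=\int_{V/E}\cH_L^{m-b}|_{Y\cap(a+E)}\,da .
\end{equation}
It suffices to check this on a tangent space $T$. Multiply the two measures on $T$ by the Haar measure on $V/T=E/(E\cap T)$ which gives mass 1 to the common image of $M$ and $L$. Both products equal $\cH^n_M$, which proves the claim.

\underline{Step 2.} Let $S$ be an admissible stratum of codimension $b$. Stratify $V$ so that $h$ vanishes on the strata of codimension $<c$. Take $x_0\in S$ as in Lemma \ref{L:nbhd}(1), and let $B\subset S$ be a compact open subset sufficiently close to $x_0$. We claim that for large $j$
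$$B+\pi^jM=B+\pi^jL=:B_j,$$
and that for all $y\in B_j$
$$\cH^{n-b}_M(B\cap(y+\pi^jM))=q^{-j(n-b)},\qquad \cH_L^{m-b}(B\cap(y+\pi^jL))=q^{-j(m-b)}.$$

Put $T=T_{x_0}S$. Suppose first that $S=x_0+T$. For some $r$, the modules $M$ and $L$ have the same sum with $T\cap\pi^{-r}M$, and $T\cap L\subset\pi^{-r}M$. For large $j$ the set $B$ is invariant under translations by $T\cap\pi^{j-r}M$. The claim follows in this case.

In general choose a complement $E'\subset E$ to $T$. Near $x_0$ the stratum $S$ is the graph of an analytic map $\sigma\colon x_0+T\to E'$ with zero differential at $x_0$. The map $z+w\mapsto z+w-\sigma(z)$, where $z\in x_0+T$ and $w\in E'$, straightens $S$. It preserves the cosets of $E$, and its differential at $x_0$ is the identity. On a small ball around $x_0$ it is therefore a bijective isometry for $M$, and for $L$ on each coset. This reduces the claim to the affine case.

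\underline{Step 3.} By Step 2 and Fubini's theorem, for large $j$
$$\int_B\theta_j^{M,c}h\,d\cH_M^{n-b}=q^{j(b-c)}\int_{B_j}h\,d\cH_M^{n-c}.$$
All strata are admissible in $B_j$. Apply (\ref{E:coarea}) to $S$, then Fubini's theorem in each coset, and then (\ref{E:coarea}) to the strata of codimension $c$. We get
$$\int_B\theta_j^{L,c}h\,d\cH_M^{n-b}=q^{j(b-c)}\int_{V/E}\int_{B_j\cap(a+E)}h\,d\cH_L^{m-c}\,da=q^{j(b-c)}\int_{B_j}h\,d\cH_M^{n-c}.$$
By bounded convergence, $\Theta_t^{M,c}h$ and $\Theta_t^{L,c}h$ have the same integral over every such $B$. Hence they agree almost everywhere on $S$.\qed

\item {\bf Proof of Theorem \ref{T:change}.} Run the recursion (\ref{E:rec}) for $f$ with $M$, and for $h$ with $L$. By Lemma \ref{L:density}, $f_c\sim h_c$ for all $c$. Sum over $c$ and average over $t$.\qed

There are only countably many lattices, so we obtain the following.

\begin{corollary}\label{C:normal}
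Let $f\in\cb$ and let $S$ be a stratum. For almost every $x\in S$, the number $\Gamma_c^Mf(x)$ depends on the lattice $M$ only through its image $M_x$ in $V/T_xS$. Denote it by $\gamma_x(M_x)$. For any compact submodule $L$ one has $\Gamma_c^Lf(x)=\gamma_x(L_x)$ at almost every $x\in S$ for which the image $L_x$ is a lattice.
\end{corollary}
\end{paragraphlist}

\section{Construction of intrinsic volumes.}\label{S:volumes}
\begin{paragraphlist}
\item For $f\in\cb$ with bounded support, a lattice $L$, and $0\leq k\leq n$, define
\begin{equation}\label{E:def}
U^L_k(f)=\int\Gamma^L_{n-k}f\,d\cH^k_L,\qquad V_k(f)=\frac1{e_k}\sum_L\ome_\Lam(L)\,U_k^L(f).
\end{equation}
Both are zero by definition for $k>n$. Put $V_k(X)=V_k(1_X)$ and $\chi=V_0$. Clearly $V_k$ is linear and $G$-invariant. By Proposition \ref{P:N}(4),
\begin{equation}\label{E:product}
U_k^{L'\oplus L''}(f\boxtimes h)=\sum_{i+j=k}U_i^{L'}(f)\,U_j^{L''}(h).
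\end{equation}

Let $f$ be a bounded constructible function on $P\times V$ which vanishes when the second variable is outside a fixed bounded set. Apply $\Gamma_{n-k}^{0\oplus L}$ and Lemma \ref{L:families}. We see that $V_k(f(s,\cdot))$ is a bounded constructible function of $s$. In particular $V_k$ takes rational values. This also justifies all uses of Fubini's theorem below.

\item {\bf Proof of Theorem \ref{T:main}(1)--(3).} Part (1) is linearity. Part (3) follows from $N^{\lambda L}=N^L$ and $\cH^k_{\lambda^{-1}L}=|\lambda|^k\cH^k_L$.

If $\dim X\leq k$, then by Proposition \ref{P:N}(2)
$$U_k^L(1_X)=\cH^k_L(X)=\int_X[\Lam\cap T_xX:L\cap T_xX]\,d\cH^k(x)$$
for $L\subset\Lam$. By Lemma \ref{L:omega}(1),(2), the sum of the integrands with weights $\ome_\Lam(L)$ is $e_k$. Hence $V_k(X)=\cH^k(X)$. If $X$ is a compact manifold of dimension $l>k$, then $\Gamma_{n-k}^L1_X=\binom{n-l}{n-k}1_X=0$ by Proposition \ref{P:N}(3).\qed

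\begin{lemma}\label{L:ambient}
If $X$ lies in a linear subspace $V'\subset V$, then $V_k(X)$ is the same in $(V,\Lam)$ and in $(V',\Lam\cap V')$.
\end{lemma}
\pf Every lattice $L$ splits as $(L\cap V')\oplus L''$. Apply (\ref{E:product}) with $h=1_{\{0\}}$ to get $U_k^L(1_X)=U_k^{L\cap V'}(1_X)$. Then use Lemma \ref{L:omega}(1).\qed
\end{paragraphlist}

\section{Kinematic formula.}
\begin{paragraphlist}
\item We start with a Crofton formula for random linear maps. Below $dA$ is the Haar probability measure on $Hom(\co^m,\Lam)$, and $da=d\cH^n$.

\begin{proposition}\label{P:gauss}
Let $f\in\cb(V)$ have bounded support and let $m\leq n$. Then
$$\int_{Hom(\co^m,\Lam)}\int_V\chi\big(1_{\co^m}(u)f(Au+a)\big)\,da\,dA=e_m\,U^\Lam_{n-m}(f),$$
where $\chi$ is taken in the variable $u\in\FF^m$, with respect to the lattice $\co^m$.
\end{proposition}
\pf \underline{Step 1.} The function $(g,x)\mapsto\Gamma_m^{g\Lam}f(x)$ on $GL(V)\times V$ is bounded and constructible. Indeed, it is obtained by applying $\Gamma_m^{0\oplus\Lam}$ to $(g,x)\mapsto f(gx)$ and replacing $x$ by $g^{-1}x$. There are countably many lattices. So by Lemma \ref{L:support}(2), all the functions $\Gamma^M_mf$, where $M$ is a lattice, vanish outside one bounded definable set of dimension $\leq n-m$.

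Let $S$ be the union of the $(n-m)$-dimensional strata of this set. Corollary \ref{C:normal} gives uniformly bounded functions $\gamma_x$ on the lattices of $V/T_xS$, for almost every $x\in S$. By definition
$$U_{n-m}^\Lam(f)=\int_S\gamma_x(\Lam_x)\,d\cH^{n-m}(x).$$

\underline{Step 2.} Let $A$ be injective. Put $L=A\co^m$, and let $E$ be its span. By (\ref{E:def}) and locality,
$$\chi\big(1_{\co^m}(u)f(Au+a)\big)=\sum_{L'\subset L}\ome_L(L')\sum_{y\in a+L}\Gamma_m^{L'}f(y).$$
The function $\Gamma^{L'}_mf$ lies in $\cb^m_E$, so it is carried by a definable set $Y\supset S$ of dimension $\leq n-m$. The integral over $a\in V$ of the inner sum equals the integral over $V/E$ of the sums of $\Gamma^{L'}_mf$ over the cosets. Here the measure on $V/E$ is the quotient of $\cH^n$ by $\cH^m_L$.

At a point $y$ where $T_yY$ is complementary to $E$, the projection $Y\to V/E$ has Jacobian $[\Lam_y:L_y]^{-1}$. The other points of $Y$ project to a null set. By Corollary \ref{C:normal}, applied to the strata of $Y$, the set $Y\setminus S$ contributes nothing, and we obtain
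$$\int_V\chi\big(1_{\co^m}(u)f(Au+a)\big)\,da=\int_S[\Lam_x:L_x]^{-1}\sum_{M'\subset L_x}\ome_{L_x}(M')\,\gamma_x(M')\,d\cH^{n-m}(x).$$
The integrand is understood to be zero where $L_x$ is not a lattice.

\underline{Step 3.} Fix $x$. The composition of $A$ with $\Lam\to\Lam_x\simeq\co^m$ is uniformly distributed. By Lemma \ref{L:omega}(3) and (\ref{E:omega}), the mean of the last integrand over $A$ is
\begin{multline*}
\kappa_m\sum_{M\subset\Lam_x}[\Lam_x:M]^{-m-1}\sum_{M'\subset M}\ome_M(M')\gamma_x(M')\\
=e_m\sum_{M'\subset\Lam_x}[\Lam_x:M']^{-m-1}\gamma_x(M')\sum_{M'\subset M\subset\Lam_x}\mu(M',M)=e_m\gamma_x(\Lam_x).
\end{multline*}
The sums converge absolutely because $\gamma_x$ is bounded.\qed

\item Next we treat the intersection of any number of sets.

\begin{theorem}\label{T:rfold}
Let $f_1,\dots,f_r\in\cb(V)$ have bounded supports. Then
$$\int_{G^{r-1}}\chi\Big(f_1\prod_{i=2}^rf_i\circ g_i\Big)dg_2\cdots dg_r=e_n^{1-r}\sum_{k_1+\dots+k_r=(r-1)n}\ \prod_{i=1}^re_{k_i}V_{k_i}(f_i).$$
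\end{theorem}
\pf Denote the left hand side by $\ck(f_1,\dots,f_r)$. Since $\chi$ is additive and $G$-invariant, and the cosets of $\Lam$ partition $V$, we have
$$\ck(f_1,\dots,f_r)=\int_{G^r}\chi\Big(1_\Lam\prod_{i=1}^rf_i\circ g_i\Big)dg_1\cdots dg_r .$$
For $A_1,\dots,A_r\in End(\Lam)$ put
$$I(A_1,\dots,A_r)=\int_{V^r}\chi\Big(1_\Lam(u)\prod_if_i(A_iu+a_i)\Big)da_1\cdots da_r.$$
This is a bounded function. For lattices $L_i\subset\Lam$, let $\Phi(L_1,\dots,L_r)$ be the mean of $I$ over all tuples with $A_i\Lam=L_i$. Then $\Phi$ is bounded, and $\Phi(\Lam,\dots,\Lam)=\ck(f_1,\dots,f_r)$.

Take lattices $M_i\subset\Lam$. Apply Proposition \ref{P:gauss}, with $m=n$, to the function $f_1\boxtimes\dots\boxtimes f_r$ on $V^r$ and the lattice $M_1\oplus\dots\oplus M_r$. The Haar measure of this lattice is $\prod_i[\Lam:M_i]\,da_i$. By Lemma \ref{L:omega}(3) and (\ref{E:product}),
$$\kappa_n^r\sum_{L_i\subset M_i}\Phi(L_1,\dots,L_r)\prod_i\frac{[\Lam:M_i]}{[M_i:L_i]^{n}}=e_n\sum_{k_1+\dots+k_r=(r-1)n}\ \prod_iU^{M_i}_{k_i}(f_i).$$
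Multiply by $\prod_i\ome_\Lam(M_i)$ and sum over all $M_i$. The right hand side becomes $e_n\sum\prod_ie_{k_i}V_{k_i}(f_i)$. The left hand side becomes the absolutely convergent sum
$$e_n^r\sum_{L_i\subset\Lam}\Phi(L_1,\dots,L_r)\prod_i\Big([\Lam:L_i]^{-n}\sum_{L_i\subset M_i\subset\Lam}\mu(M_i,\Lam)\Big)=e_n^r\,\Phi(\Lam,\dots,\Lam).$$
The theorem follows.\qed

\item {\bf Proof of Theorem \ref{T:main}(5).} Let $D$ be the intersection of $\Lam$ with a linear subspace of dimension $n-j$. By part (2), $V_{n-j}(D)=1$ and the other intrinsic volumes of $D$ vanish. So Theorem \ref{T:rfold} with $r=2$ gives
\begin{equation}\label{E:crofton}
\int_G\chi(X\cap hD)\,dh=\frac{e_je_{n-j}}{e_n}\,V_j(X).
\end{equation}
With $r=3$ it gives
$$\int_G\int_G\chi(X\cap gY\cap hD)\,dh\,dg=\frac{e_{n-j}}{e_n^2}\sum_{k+l=n+j}e_ke_lV_k(X)V_l(Y).$$
Evaluate the inner integral by (\ref{E:crofton}).\qed
\end{paragraphlist}

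\section{Weyl principle.}
\begin{paragraphlist}
\item Here we prove Theorem \ref{T:main}(4). By Lemma \ref{L:ambient} we may assume that $X$ and $X'$ lie in the same space $V$. The isometry extends to an isometry $\iota\colon Z\to Z'$ of their closures, and $\iota$ preserves Hausdorff measures.

Let $\cl_i$ be the finite set of lattices $L$ with $\pi\Lam\subset L\subset\Lam$ and $[\Lam:L]=q^i$. Let $\cl=\bigcup_i\cl_i$. A \emph{system} on $Z$ is a family $(u^L)_{L\in\cl}$ of functions in $\cb$, vanishing outside $Z$, such that $u^M\sim u^L$ for every pair $M,L\in\cl$. The relation $\sim$ is the one defined for this pair in Section \ref{S:change}. Systems $u$ on $Z$ and $\tilde u$ on $Z'$ \emph{match} if for all $i$
$$\sum_{L\in\cl_i}u^L=\sum_{L\in\cl_i}\tilde u^L\circ\iota\quad\text{on }Z.$$

\begin{lemma}\label{L:match}
Let $u,\tilde u$ be matching systems with members in $\cb^c$, and put $k=n-c$.
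\newline
(1) For each $i$, the sum $\sum_{L\in\cl_i}\int u^L\,d\cH^k_L$ is the same for $u$ and $\tilde u$.
\newline
(2) $(\Theta_t^{L,c}u^L)$ and $(\Theta_t^{L,c}\tilde u^L)$ are matching systems.
\end{lemma}
\pf Let $S\subset Z$ be a finite disjoint union of $k$-dimensional strata such that all $u^L$ vanish $\cH^k$-almost everywhere outside $S$. For almost every $y\in S$, the value $u^L(y)$ depends only on the image $L_y$ of $L$ in $V/T$, where $T=T_yS$. For $0\leq l\leq c$, let $a_l(y)$ be its mean over the lattices of index $q^l$ between $\pi\Lam_y$ and $\Lam_y$. Put $a_l=0$ outside $S$, and define $\tilde a_l$ on $Z'$ in the same way.

Let $w\in T$. The stabilizer of the pair $(T,w)$ in $GL(\Lam)$ maps onto $GL(\Lam_y)$. All such pairs with a given value of $|w|$ are $GL(\Lam)$-equivalent. Averaging over the stabilizer, we get
\begin{gather}
\sum_{L\in\cl_i}u^L(y)=\sum_{l\leq i}\alpha_{il}\,a_l(y),\label{E:w1}\\
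\sum_{L\in\cl_i,\ w\in L}[\Lam\cap T:L\cap T]\,u^L(y)=\sum_l\beta_{il}(|w|)\,a_l(y).\label{E:w2}
\end{gather}
The numbers $\alpha_{il}$ and the functions $\beta_{il}$ depend only on $n,k,q$. For $i\leq c$ we have $\alpha_{ii}>0$, because some $L\in\cl_i$ contains $\Lam\cap T$. So the system (\ref{E:w1}) is triangular, and matching implies that $a_l=\tilde a_l\circ\iota$ holds $\cH^k$-almost everywhere. Integrating (\ref{E:w2}) with $w=0$ gives (1).

The families in (2) are systems by Lemma \ref{L:density}. Fix $x\in Z$. Let $j$ be large and let $y\in S$ satisfy $|y-x|\leq q^{-j}$. By (Wb) there is $w\in T_yS$ with $|y-x-w|\leq q^{-1}|y-x|$. Then $|w|=|y-x|$, and for every $L\in\cl$ the conditions $y-x\in\pi^jL$ and $w\in\pi^jL$ are equivalent. Applying (\ref{E:w2}) to $\pi^{-j}w$, we obtain
$$\sum_{L\in\cl_i}\theta_j^{L,c}u^L(x)=q^{jk}\int_{|y-x|\leq q^{-j}}\sum_l\beta_{il}(q^j|y-x|)\,a_l(y)\,d\cH^k(y).$$
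The right hand side is preserved by $\iota$. Passing to the limit proves (2).\qed

\item By (\ref{E:rec}) and Lemma \ref{L:match}(2), if $u$ and $\tilde u$ match, then so do $(N^Lu^L)$ and $(N^L\tilde u^L)$. The constant systems $1_X$ and $1_{X'}$ match. Hence $(\Gamma_{n-k}^L1_X)$ and $(\Gamma^L_{n-k}1_{X'})$ match. Since $\ome_\Lam$ is constant on each $\cl_i$, Lemma \ref{L:match}(1) gives $V_k(X)=V_k(X')$. This completes the proof of Theorem \ref{T:main}.\qed

\item Let us verify Example \ref{Ex}. For $n=1$, $\chi(X)$ is the sum over all $x$ of $1_X(x)$ minus the mean density of $X$ at $x$. For the squares only the origin contributes. The two limiting densities there are $\frac{q}{2(q+1)}$ and $\frac1{2(q+1)}$, with mean $\frac14$.

For the cone, (\ref{E:rec}) gives $\Gamma^L_n1_C=(1-\cH^k_L(C\cap L))1_{\{0\}}$. Since $y\in T_yC$, formula (\ref{E:w2}) shows that $\sum_L\ome_\Lam(L)\cH_L^k(C\cap L)$ is the integral over $C$ of a function of $|y|$ which does not depend on $C$. By homogeneity it is a universal multiple of $\cH^k(C\cap\Lam)$. Taking for $C$ a linear subspace, we see that the factor is 1. For the cubic, Hensel's lemma gives $\cH^2(C\cap\Lam)=(q+1-a)/(q+1)$.
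\end{paragraphlist}

\section{Hadwiger type theorem.}
\begin{paragraphlist}
\item {\bf Proof of Theorem \ref{T:hadwiger}.} Identify $\Lam$ with $\co^n$. We have $V_k(\co^l)=\delta_{kl}$. So it suffices to show that an invariant $\phi$ which vanishes on $\co^l\times\{0\}$ for all $0\leq l\leq n$ is zero. By induction on $n$ and transitivity of $G$ on hyperplanes, $\phi$ vanishes on polyhedra contained in a hyperplane.

Extend $\phi$ linearly to the span $\cp$ of indicator functions of bounded polyhedra. Let $\cp_k\subset\cp$ consist of the functions which are locally constant outside a finite union of affine subspaces of dimension $\leq k$. Then $\cp_{n-1}=\cp$. Also $\phi$ vanishes on $\cp_{-1}$, by translation invariance and $\phi(\Lam)=0$. Let $0\leq k<n$, assume that $\phi(\cp_{k-1})=0$, and take $f\in\cp_k$. Let $F_1,\dots,F_s$ be the distinct exceptional subspaces of dimension $k$.

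\underline{Step 1.} The sets
$$Q_i=\{x: dist(x,F_i)<dist(x,F_j)\text{ for all }j\neq i\}$$
are polyhedra. Their indicator functions are locally constant outside the pairwise intersections of the $F_j$. So $f-\sum_if1_{Q_i}\in\cp_{k-1}$, and $F_i$ is the only $k$-dimensional exceptional subspace needed for $f1_{Q_i}$. Thus we may assume that there is just one such subspace $F$, and that $0\in F$.

\underline{Step 2.} Consider the finitely many affine functions used to define $f$. Let $R\subset F$ be the union of the zero sets of those which are not identically zero on $F$, together with the traces of the smaller exceptional subspaces. It is a finite union of proper affine subspaces of $F$.

Near a point $x\in F\setminus R$, an inequality $|\ell|\leq|\ell'|$ has a constant truth value unless both $\ell$ and $\ell'$ vanish on $F$. Hence near $x$ the function $f$ is the pull-back of an $\FF^\times$-invariant function $h_x$ on $V/F$, which is locally constant outside 0. The function $h_x$ is determined by the truth values of the inequalities at $x$. So only finitely many $h_x$ occur.

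The pointwise stabilizer of $F$ in $GL(\Lam)$ acts transitively on $\mathbb P(V/F)$, and an open subgroup of it fixes all $h_x$. Let $\bar f$ be the mean of the transforms of $f$ under a finite set of coset representatives. Then $\phi(\bar f)=\phi(f)$. Near $x\in F\setminus R$, the function $\bar f$ equals a constant $c(x)$ outside $F$. Here $c$ is locally constant on $F\setminus R$, and its extension by zero lies in $\cp$. Replace the values of $\bar f$ on $F\setminus R$ by $c$. This does not change $\phi(\bar f)$, and it produces an element of $\cp_{k-1}$. Hence $\phi(f)=0$.\qed

\item The group $G$ cannot be replaced by the full affine group.

\begin{proposition}\label{P:nogo}
Let $n\geq2$. A finitely additive complex valued function $\phi$ on bounded polyhedra which is invariant under all affine automorphisms vanishes on points.
\end{proposition}
\pf We may assume that $V=\FF^2$. Since $\phi(\Lam)=q^2\phi(\pi\Lam)=q^2\phi(\Lam)$, the function $\phi$ vanishes on compact open sets. Let $C=\{(x,y): |x|\leq|y|,\ y\neq0\}$. For $g\in GL(V)$ we have
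$$\phi(gC\cap\Lam)=\phi(C\cap g^{-1}\Lam)=\phi(C\cap\Lam),$$
because the last two sets differ by compact open sets. The cone $C$ is a disjoint union of $q$ linear images of itself, so $\phi(C\cap\Lam)=0$. The set $V\setminus\{0\}$ is a disjoint union of two linear images of $C$. Hence $\phi(\Lam\setminus\{0\})=0$, and $\phi(\{0\})=0$.\qed
\end{paragraphlist}

\section{Valuations as finitely additive measures.}\label{S:val}
\begin{paragraphlist}
\item We recall the definitions from \cite{A1}. Consider the line bundle over the Grassmannian $Gr_k^V$ whose fiber over $T$ is the space of complex Lebesgue measures on $T$. Its continuous sections form $Val_k(V)$, and its sections with open stabilizer in $GL(V)$ form $Val_k^\infty(V)$. One takes direct sums over $0\leq k\leq n$. Pull-back to a subspace is restriction of sections. The normalized spherical vector is the section $T\mapsto\cH^k|_T$.

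A \emph{Crofton measure} of degree $k$ is a complex Radon measure on the affine subspaces of codimension $k$ which is invariant under translations and under an open subgroup of $GL(V)$. These are the smooth sections of the bundle $\mathcal M^V_{n-k}$ of \cite{A1}. We use two facts.
\begin{itemize}
\item (\cite{AB}; \cite{A1}, Section 8.) Each $\phi\in Val_k^\infty(V)$ has a unique Crofton measure $m_\phi$ such that $\phi(T)(A)=m_\phi\{E:E\cap A\neq\emptyset\}$ for all $T\in Gr_k^V$ and all compact $A\subset T$.
\item (\cite{A1}, formula (14.1).) If the degrees of $\phi$ and $\psi$ add up to at most $n$, then $m_{\phi\cdot\psi}$ is the image of $m_\phi\times m_\psi$ under $(E,E')\mapsto E\cap E'$.
\end{itemize}

\item {\bf Proof of Theorem \ref{T:val}(1).} A non-empty intersection of compact convex sets is compact convex. Hence the indicator functions of members of the convex ring span the sum of the spaces $C_c^\infty(E)$ of compactly supported locally constant functions, over all affine subspaces $E$. The sum is direct, since a non-zero element of $C_c^\infty(E)$ is not supported on finitely many proper affine subspaces.

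So a translation invariant finitely additive function is the same as an arbitrary choice of a Lebesgue measure on each linear subspace. In other words, it is a section of the above bundles. The map $g\mapsto gT$ from $GL(V)$ to $Gr_k^V$ is open. Therefore the two notions of continuity agree, and so do the two notions of smoothness.\qed

\item {\bf Proof of Theorem \ref{T:val}(2).} By Section \ref{S:volumes}, the integrand in (\ref{E:ext}) is bounded and measurable, and it has bounded support. Additivity, invariance, and homogeneity follow from those of $\chi$ and $m_\phi$.

If $\dim X\leq k$, then almost every $E$ meets $X$ in a finite set, whose cardinality is $\chi(X\cap E)$. By the change of variables formula, $\phi(X)$ is then the integral over $X$ of the density $\phi(T_xX)$. If $X$ is a compact manifold of dimension greater than $k$, then for almost every $E$ the set $X\cap E$ is empty or a compact manifold of positive dimension. So $\phi(X)=0$. In particular (\ref{E:ext}) agrees with part (1) on compact convex sets.

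Each affine subspace is partitioned into unit balls. So (\ref{E:crofton}) says that $V_k$ has the form (\ref{E:ext}) with a $G$-invariant Crofton measure. By Theorem \ref{T:main}(2), the corresponding section is the normalized spherical vector.

Finally let $V'\subset V$ be a subspace. If $\dim V'<k$, then both the pull-back and the restriction of $\phi$ vanish. Otherwise the image of $m_\phi$ under $E\mapsto E\cap V'$ is a Crofton measure on $V'$. By uniqueness it is the Crofton measure of the pull-back of $\phi$. Lemma \ref{L:ambient} now shows that the pull-back extends to the restriction of (\ref{E:ext}).\qed

\item {\bf Proof of Theorem \ref{T:val}(3).} By the description of $m_{\phi\cdot\psi}$,
$$(\phi\cdot\psi)(X)=\iint\chi(X\cap E\cap E')\,dm_\phi(E)\,dm_\psi(E')=\int\phi(X\cap E')\,dm_\psi(E').$$
If the degrees add up to more than $n$, then $E\cap E'$ is empty for almost all pairs, and all three expressions vanish. The same description of the product of real even valuations is due to Bernig \cite{Be}.

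Next, by (\ref{E:ext}) and Theorem \ref{T:main}(5) with $j=0$,
$$\int_G\phi(X\cap gY)\,dg=\sum_{l=0}^n\frac{e_le_{n-l}}{e_n}\,V_l(Y)\int V_{n-l}(X\cap E)\,dm_\phi(E).$$
By the formula just proved, the last integral equals $(\phi\cdot V_{n-l})(X)$.\qed
\end{paragraphlist}

\begin{thebibliography}{99}
\bibitem{A1} S. Alesker, Non-Archimedean analogue of the space of valuations on convex sets. arXiv:2401.09131.
\bibitem{A2} S. Alesker, Towards Hodge-Riemann relations for non-Archimedean analogs of valuations on convex sets. arXiv:2606.25641.
\bibitem{A3} S. Alesker, Mixed hard Lefschetz and mixed Hodge-Riemann relations for the space of non-Archimedean valuations. arXiv:2612.14799.
\bibitem{AB} S. Alesker, J. Bernstein, Range characterization of the cosine transform on higher Grassmannians. Adv. Math. 184 (2004), 367--379.
\bibitem{Be} A. Bernig, Valuations with Crofton formula and Finsler geometry. Adv. Math. 210 (2007), 733--753.
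\bibitem{BK} L. Br\"ocker, M. Kuppe, Integral geometry of tame sets. Geom. Dedicata 82 (2000), 285--323.
\bibitem{BKL} P. B\"urgisser, A. Kulkarni, A. Lerario, Nonarchimedean integral geometry. arXiv:2206.03708.
\bibitem{Cl} R. Cluckers, Analytic $p$-adic cell decomposition and integrals. Trans. Amer. Math. Soc. 356 (2004), 1489--1499.
\bibitem{CCL} R. Cluckers, G. Comte, F. Loeser, Local metric properties and regular stratifications of $p$-adic definable sets. Comment. Math. Helv. 87 (2012), 963--1009; arXiv:0910.0799.
\bibitem{CH} R. Cluckers, D. Haskell, Grothendieck rings of $\ZZ$-valued fields. Bull. Symbolic Logic 7 (2001), 262--269.
\bibitem{CoH} G. Comte, I. Halupczok, Motivic Vitushkin invariants. arXiv:2206.15412.
\bibitem{De} J. Denef, On the evaluation of certain $p$-adic integrals. S\'eminaire de th\'eorie des nombres, Paris 1983--84, Progr. Math. 59, 25--47.
\bibitem{DD} J. Denef, L. van den Dries, $p$-adic and real subanalytic sets. Ann. of Math. 128 (1988), 79--138.
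\bibitem{Du} N. Dutertre, Euler obstruction and Lipschitz-Killing curvatures. arXiv:1405.6152.
\bibitem{Fo} A. Forey, A motivic local Cauchy-Crofton formula. arXiv:1711.03811.
\bibitem{Fu} J. H. G. Fu, Curvature measures of subanalytic sets. Amer. J. Math. 116 (1994), 819--880.
\bibitem{Ha} P. Hall, The Eulerian functions of a group. Quart. J. Math. 7 (1936), 134--151.
\bibitem{KR} D. Klain, G.-C. Rota, Introduction to geometric probability. Cambridge University Press, 1997.
\bibitem{KL} A. Kulkarni, A. Lerario, $p$-adic integral geometry. arXiv:1908.04775.
\bibitem{McM} P. McMullen, Non-linear angle-sum relations for polyhedral cones and polytopes. Math. Proc. Cambridge Philos. Soc. 78 (1975), 247--261.
\bibitem{SD} P. Scowcroft, L. van den Dries, On the structure of semialgebraic sets over $p$-adic fields. J. Symbolic Logic 53 (1988), 1138--1164.
\bibitem{Se} J.-P. Serre, Classification des vari\'et\'es analytiques $p$-adiques compactes. Topology 3 (1965), 409--412.
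\bibitem{Ta} J. E. Taylor, A Gaussian kinematic formula. Ann. Probab. 34 (2006), 122--158.
\end{thebibliography}

\end{document}
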